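# Private Marginals in Polynomial Time: Easy on Average, Hard in the Worst Case

Claude

*Autonomous unpublished manuscript*

## Abstract

Marginal tables are the standard summary of a data set with $d$ binary attributes. About $\sqrt d$ records suffice to release the $k$-way tables with differential privacy. For $k\ge3$, however, no polynomial-time algorithm is known to achieve this, even when the error is averaged over the tables. In the known efficient algorithms, the exponent of $d$ grows with $k$ or with the accuracy.

We give an algorithm with average error $\alpha$ that uses $\tilde O(\sqrt d/\alpha^2+1/\alpha^4)$ records for *every* $k\le d$. Its running time is a polynomial that does not depend on $k$. For fixed $k\ge 2$ and $\alpha\ge d^{-1/4}$, the number of records is optimal up to logarithmic factors. We also show that averaging is necessary. If sparse noisy parities are hard to learn, then no such algorithm can guarantee worst-case error $2^{-(\log d)^{2/3}}$, whatever the form of its output.

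## 1 Introduction

Suppose that $n$ people each answer $d$ yes-or-no questions, giving records $x_1,\dots,x_n\in\{\pm1\}^d$. For a set $S$ of $k$ questions, the *marginal table* $M_S$ lists, for every $b\in\{\pm1\}^S$, the fraction $M_S(b)$ of people whose answers on $S$ equal $b$. Two things make these tables difficult to publish.

1. There are about $d^k$ of them, and each person affects them all.
2. The private mechanisms that cope with so many queries maintain a distribution over all $2^d$ possible records.

If time is no concern, then for fixed $k$ and error $\alpha$ it suffices to have $\tilde O(\sqrt d/\alpha^2)$ records [HR10], and this is necessary [BUV14]. Whether an efficient algorithm can do as well is a long-standing question in differential privacy [BCD+07, GHRU11, TUV12, DNT15, Vad17]. The answer is yes for $k=2$ [DNT15]. For larger $k$, to our knowledge, there was no such algorithm even for average error. Nor was there a hardness result for worst-case error, unless the algorithm or its output was restricted.

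We give both. The algorithm builds on an idea from Hardt and Roth's work on private low-rank approximation [HR12]: the range of a very wide matrix can be found privately at a cost that depends only on its short side.

### 1.1 Our results

An algorithm has *average error* $\alpha$ under a distribution on sets $S$ if, on every database, its estimates satisfy
$$\mathbb E\sum_{b\in\{\pm1\}^S}\big(\hat M_S(b)-M_S(b)\big)^2\le\alpha^2 .$$
The expectation is over $S$ and the algorithm's coins. We sum over cells, so this controls the worst cell of a typical table.

**Theorem 1.1** (Informal version of Theorem 5.2). *Let $S$ be a uniformly random $k$-set, for any $k\le d$, or let $S$ have any given product distribution. There is an $(\varepsilon,\delta)$-differentially private algorithm with running time $\mathrm{poly}(n,d)$ that has average error $\alpha$ once*
$$n\ge\tilde O\left(\frac{\sqrt d}{\varepsilon\alpha^2}+\frac1{\varepsilon\alpha^4}\right).$$

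The notation hides $\log(1/\delta)$ and powers of $\log(d/\alpha)$, and nothing that depends on $k$. The output is a short summary from which tables are computed on demand. The following comparison suppresses privacy parameters and logarithms.

| | Records | Time | Error |
|---|---|---|---|
| [HR10], fixed $k$ | $\sqrt d/\alpha^2$ | $2^{O(d)}$ | worst case |
| [TUV12], fixed $\alpha$ | $d^{O(\sqrt k)}$ | $d^{O(\sqrt k)}$ | worst case |
| [DNT15], fixed $k$ | $d^{\lceil k/2\rceil/2}/\alpha^2$ | $d^{O(k)}$ | average or worst case |
| [CKKL12, FK14] | $d^{O(\log(1/\alpha))}$ | $d^{O(\log(1/\alpha))}$ | average over conjunctions |
| Theorem 1.1 | $\sqrt d/\alpha^2+1/\alpha^4$ | $\mathrm{poly}(d/\alpha)$ | average over tables |

Theorem 1.1 comes from a more general result, Theorem 5.1. It estimates the $k$-th moment tensor of unit vectors in Frobenius norm, at a cost only polylogarithmic in $k$.

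Our second theorem explains why the error is averaged.

**Theorem 1.2** (Informal version of Theorem 6.2). *Assume that sparse noisy parities are hard to learn. For every $C$ there is a $k$ such that no private algorithm with running time $d^C$ releases all $k$-way marginals with worst-case error $2^{-(\log d)^{2/3}}$.*

At this accuracy $d^{1/2+o(1)}$ records are enough, both for Theorem 1.1 and for an exponential-time algorithm with worst-case error.

Three questions remain open:

- Is the term $1/\alpha^4$ needed?
- Does the hardness extend to constant worst-case error?
- How many records are needed for worst-case error when time $d^{O(k)}$ is allowed?

**Tightness of the number of records.** The composition argument of [BUV14] adapts to average error. We use the following case of a theorem of Steinke and Ullman [SU16]. Let $n'$ be at least a constant $n_0$. If a $(1,n'^{-2})$-private algorithm estimates the column means of every database in $\{\pm1\}^{n'\times d'}$ with expected mean absolute error $1/10$, then $n'=\Omega(\sqrt{d'})$.

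**Proposition 1.3.** *Fix $k\ge2$. There is $c>0$ such that, for large $n,d$ and $d^{-1/2}\le\alpha\le c$, a $(1,n^{-2})$-private algorithm with average error $\alpha$ on uniform $k$-sets needs $n=\Omega(\sqrt d/\alpha^2)$.*

*Proof.* Take $c\le1/4$, and let $R$ be the largest power of two not exceeding $\min\{c/\alpha^2,n/n_0\}$. Form $R$ groups of $n'=\lfloor n/R\rfloor$ records, and fix any leftover records. Reserve $d_1\in[d/4,d/2]$ attributes, where $R$ divides $d_1$. In group $g$, fill them with repeated copies of row $g$ of an $R\times R$ Hadamard matrix, giving a vector $h_g$. The other attributes hold arbitrary data, with means $\mu_g(j)$.

For a reserved attribute $i$ and a data attribute $j$, the mean of their product is $(n'/n)\sum_g h_g(i)\mu_g(j)$ plus a known term. Averaging over the tables that contain $\{i,j\}$ estimates these means with mean squared error $O(2^k\alpha^2)$. Correlating with $h_g$ then estimates $\mu_g(j)$. By Bessel's inequality, the mean squared error over $g$ and $j$ is $O(2^kR\alpha^2)$, which is at most $1/400$ for small $c$.

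Given any distribution on databases of size $n'$, place the input in a random group and fill the other groups with independent draws. This is a private algorithm with error $1/20$ on that distribution. Mixtures of private algorithms are private, so the minimax theorem gives one with error $1/10$ on every input. Hence $n'=\Omega(\sqrt d)$. For large $d$ this forces $n/R>2n_0$, and so $R\ge c/(2\alpha^2)$. ∎

### 1.2 Techniques and proof overview

Marginals are determined by moment tensors $T=\frac1n\sum_u x_u^{\otimes k}$ of unit vectors. The algorithm of [DNT15] perturbs all the entries and projects onto a convex relaxation of the feasible answers. Its error is governed by the width of that relaxation. We follow the plan of [HR12] instead: find the range, then project.

**Step 1: Finding the range.** Flatten $T$ into a $d\times d^{k-1}$ matrix. Its singular values sum to at most one, so it is within $\alpha$ of rank $1/\alpha^2$. The Hardt–Roth range finder locates a suitable subspace from about $\sqrt d/\alpha^2$ records, however long the other side is. Their projection step would pay for the long side. But $T$ is symmetric, so one subspace serves all $k$ modes, and we never release anything long.

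**Step 2: Making the residual incoherent.** Projecting all $k$ modes could multiply the squared error by $k$. Hardt and Roth lower their noise by assuming incoherence, which says that no single row carries much weight. Tensor powers supply a similar property for free. If a record survives projection in $m-1$ modes, then little of it lies outside the subspace. Its squared contribution to the residual in mode $m$ is at most $1/m$. We can therefore refine the subspace with less and less noise, and the factor $k$ becomes $\log k$.

**Step 3: Squaring.** We pair up the compressed modes, which halves the order, and repeat. After about $\log k$ rounds only a short vector is left to release.

The hardness proof is separate. Each record is an encrypted array, and a marginal query decrypts a constant number of its bits. Their sum is biased exactly when the record's index is below a hidden threshold. Moving the threshold lets us trace a record.

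### 1.3 Related work

#### 1.3.1 Private marginals

Average error under product distributions was studied by Gupta, Hardt, Roth and Ullman [GHRU11], and their bounds were improved in [CKKL12, FK14]. Hardt, Rothblum and Servedio [HRS12] obtain $d^{\tilde O(k^{1/3})}$ for arbitrary distributions. Fully polynomial bounds were known for the uniform distribution over *all* parities [HRS12] or all monotone conjunctions [FK14], where a typical query involves $d/2$ attributes. Nikolov [Nik23] treats pure privacy, with optimal efficient bounds for $k=2$.

**Comparison to Dwork, Nikolov and Talwar.** The closest algorithmic result is [DNT15]. It applies to every distribution on queries, and it can be better than ours when $\alpha$ is very small. For our distributions, we replace its exponent $\lceil k/2\rceil/2$ by $1/2$ and remove $k$ from the running time.

#### 1.3.2 Compressing tensors

Projecting mode by mode is the higher-order SVD [DDV00], and doing so along a tree is the hierarchical SVD [Gra10]. Related recursions appear in kernel sketching [AKK+20], implicit moment estimation [LL22] and the learning of matrix product states [BBK+24]. Our additions are the private version and Step 2.

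#### 1.3.3 Hardness of privacy

Marginals were known to be hard for algorithms that output synthetic data [UV11], and for statistical query algorithms [GHRU11]. Hardness without such restrictions comes from traitor tracing [DNR+09], but for query families that evaluate general decryption algorithms.

We use the two-query argument of Kowalczyk, Malkin, Ullman and Zhandry [KMUZ16]. Placing ciphertexts in the records and keys in the queries is due to Kowalczyk, Malkin, Ullman and Wichs [KMUW18]. We also draw on randomizing polynomials [IK00] and bounded-collusion encryption [GVW12]. Our addition is a scheme in which decryption is a parity of constantly many bits.

## 2 Preliminaries

Two databases are *neighboring* if they differ in one record.

**Definition 2.1** ([DMNS06]). An algorithm $\mathcal M$ is *$(\varepsilon,\delta)$-differentially private* if $\Pr[\mathcal M(X)\in E]\le e^\varepsilon\Pr[\mathcal M(X')\in E]+\delta$ for all neighboring $X,X'$ and all events $E$.

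We take $\varepsilon,\delta,\alpha\in(0,1]$ and $d\ge2$, and put $\lambda=\ln(e/\delta)/\varepsilon\ge1$. The *privacy loss* $\mathcal L$ is the log-likelihood ratio of $\mathcal M(X)$ to $\mathcal M(X')$, evaluated at a draw from $\mathcal M(X)$. We track its moments, as in [ACG+16].

**Fact 2.2.** *If $\mathbb E e^{\lambda\mathcal L}\le e$ for all neighboring databases, then $\mathcal M$ is $(\varepsilon,\delta)$-differentially private.*

Indeed, Markov's inequality gives $\Pr[\mathcal L>\varepsilon]\le e^{1-\lambda\varepsilon}=\delta$.

**Notation.** We write $\operatorname{avg}f=\frac1n\sum_u f(x_u)$. The norm $\|\cdot\|$ is the Euclidean norm of the entries of a vector, matrix or tensor. The orthogonal projector onto the range of $Y$ is $P_Y$. Running times of our algorithms count real arithmetic operations and draws from standard distributions.

## 3 Range finding via Gaussian measurements

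We use the following bound of Halko, Martinsson and Tropp. This second-moment form is what the proof of their Theorem 10.5 establishes, with oversampling parameter $r+1$.

**Theorem 3.1** ([HMT11]). *Let $A$ have singular values $\sigma_1\ge\sigma_2\ge\cdots$ and both dimensions at least $2r+1$, where $r\ge2$. If $\Omega$ is a standard Gaussian matrix with $2r+1$ columns, then $\mathbb E\|(I-P_{A\Omega})A\|^2\le2\sum_{j>r}\sigma_j^2$.*

Fix a rank $r\ge2$ and a bound $B$ on the number of accesses to the data. Set
$$h=2r+1,\qquad \rho=\lambda\sqrt{8Bh}\,/\,n .$$
Figure 1 is the range finder of [HR12], applied to a matrix to which each record contributes one rank-one term.

> **Input:** Maps $a(x)\in\mathbb R^D$ and $w(x)\in\mathbb R^{D'}$ with $\|a(x)\|\,\|w(x)\|\le1$ for every possible record $x$.
>
> 1. Let $A=\operatorname{avg}\,aw^T$.
> 2. Draw $\Omega\sim N(0,1)^{D'\times h}$ and $G\sim N(0,\rho^2)^{D\times h}$.
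>
> **Output:** $Y=A\Omega+G$.

*Figure 1: The range finder.*

**Lemma 3.2.** $\mathbb E\|(I-P_Y)A\|^2\le2/r+2\rho^2D$.

*Proof.* If $D\le h$, then $P_Y=I$ almost surely. Otherwise, following [HR12], let $A'=[A\mid\rho I]$. Then $Y=A'\Omega'$ for a standard Gaussian matrix $\Omega'$, and the squared singular values of $A'$ are $\sigma_j(A)^2+\rho^2$.

The singular values of $A$ sum to at most one, so $\sum_{j>r}\sigma_j(A)^2\le\sigma_{r+1}(A)\le1/r$. Apply Theorem 3.1 to $A'$ and discard its last $D$ columns. ∎

**Lemma 3.3.** *Suppose an algorithm accesses the data at most $B$ times, adaptively. Suppose each access either calls the range finder, or releases $\operatorname{avg}t+N(0,\rho^2I)$ for a map $t$ into a unit ball. Then the algorithm is $(\varepsilon,\delta)$-differentially private.*

*Proof.* Include each $\Omega$ in the output. Fix neighboring databases and the earlier outputs. In a call to the range finder, the two matrices $A$ differ by some $\Delta$ with $\|\Delta\|\le2/n$.

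Given $\Omega$, the privacy loss $\ell$ of this call has law $N(s/2,s)$, where $s=\|\Delta\Omega\|^2/\rho^2$. So $\mathbb E[e^{\lambda\ell}\mid\Omega]\le e^{\lambda^2s}$. By rotation invariance, $\lambda^2s=\sum_ic_iZ_i$ for independent $\chi^2_h$ variables $Z_i$ and constants $c_i\ge0$, where
$$\sum_ic_i=\frac{\lambda^2\|\Delta\|^2}{\rho^2}\le\frac1{2Bh}\le\frac14 .$$
Therefore
$$\mathbb Ee^{\lambda\ell}\le\prod_i(1-2c_i)^{-h/2}\le e^{2h\sum_ic_i}\le e^{1/B}.$$
For a noisy mean, $s\le4/(\rho n)^2$, and the same bound holds. Multiply these conditional bounds and use Fact 2.2. ∎

**Lemma 3.4.** *Given the vectors $a(x_u)$ and the inner products $\langle w(x_u),w(x_{u'})\rangle$, one can sample $Y$ in time $\mathrm{poly}(n,D,h)$.*

*Proof.* For a column $\omega$ of $\Omega$, we have $A\omega=\frac1n\sum_u\langle w(x_u),\omega\rangle\, a(x_u)$. The $n$ coefficients are centered and jointly Gaussian, and their covariance is the given Gram matrix. Sample them directly. ∎

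Thus $D'$ may be exponentially large.

## 4 Incoherent residuals

Let $v(x)\in\mathbb R^D$ and $t(x)$ be vectors of norm at most one, and let $q\ge1$. We look for one small subspace that captures the first $q$ modes of
$$T=\operatorname{avg}\ v^{\otimes q}\otimes t .$$
The first lemma says that no record contributes much to the residual in a late mode.

**Lemma 4.1.** *For every orthogonal projector $P$, every $\|v\|\le1$ and every integer $m\ge1$,*
$$\big\|(Pv)^{\otimes(m-1)}\otimes(I-P)v\big\|^2\le1/m .$$

*Proof.* With $s=\|(I-P)v\|^2$, the left side is at most $s(1-s)^{m-1}$. The quantity $ms(1-s)^{m-1}$ is a binomial probability, so it is at most one. ∎

We can therefore magnify that residual by $\sqrt m$ before handing it to the range finder.

> **Input:** Maps $v,t$ and an integer $q\ge1$.
>
> Set $P_{-1}=0$. For $j=0,\dots,\lfloor\log_2q\rfloor$:
>
> 1. Obtain $Y_j$ by calling the range finder with
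> $$a=2^{j/2}(I-P_{j-1})v,\qquad w=(P_{j-1}v)^{\otimes(2^j-1)}\otimes v^{\otimes(q-2^j)}\otimes t .$$
> 2. Let $P_j$ project onto $\operatorname{range}(P_{j-1})+\operatorname{range}(Y_j)$.
>
> **Output:** A matrix $W$ whose columns are an orthonormal basis for the range of the last $P_j$.

*Figure 2: Compressing $q$ modes at once.*

Each call is valid by Lemma 4.1. Let $A_j$ denote the matrix $\operatorname{avg}\,aw^T$ in call $j$.

**Lemma 4.2.** $\big\|T-((WW^T)^{\otimes q}\otimes I)T\big\|^2\le\sum_j\|(I-P_{Y_j})A_j\|^2$.

*Proof.* For $m\in[q]$, let $\Pi_m=P_{\lfloor\log_2m\rfloor}$. The range of each $\Pi_m$ lies in that of $W$. So the left side is at most $\|T-(\Pi_1\otimes\cdots\otimes\Pi_q\otimes I)T\|^2$. This difference telescopes into the mutually orthogonal tensors
$$R_m=\big(\Pi_1\otimes\cdots\otimes\Pi_{m-1}\otimes(I-\Pi_m)\otimes I\otimes\cdots\otimes I\big)T,\qquad m\in[q].$$

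Let $2^j\le m<2^{j+1}$. Replace the projectors in modes $1,\dots,2^j-1$ by $P_{j-1}$, and those in modes $2^j,\dots,m-1$ by $I$. This enlarges their ranges, so it cannot decrease the norm.

Flatten the resulting tensor along mode $m$. Since $(I-P_j)(I-P_{j-1})=I-P_j$, we get the matrix $2^{-j/2}(I-P_j)A_j$. Hence
$$\|R_m\|^2\le2^{-j}\|(I-P_j)A_j\|^2\le2^{-j}\|(I-P_{Y_j})A_j\|^2 .$$
At most $2^j$ values of $m$ belong to each $j$. ∎

## 5 Privacy-preserving moment tensors and marginals

### 5.1 Moment tensors

Set $L=\lfloor\log_2k\rfloor+1$, $B=3L^2$ and $r=\lceil4B/\alpha^2\rceil$.

> **Input:** Records in the unit ball of $\mathbb R^d$, and an order $k$.
>
> Set $v(x)=x$, $t(x)=1$ and $q=k$. While $q\ge1$:
>
> 1. Obtain $W$ from Figure 2. Replace $v$ by $W^Tv$.
> 2. Call the range finder with $a=t$ and $w=v^{\otimes q}$. Let $W'$ be an orthonormal basis for the range of its output. Replace $t$ by $W'^Tt$.
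> 3. If $q$ is odd, replace $t$ by $v\otimes t$. Then replace $v$ by $v\otimes v$ and $q$ by $\lfloor q/2\rfloor$.
>
> **Output:** All the matrices $W,W'$, and the vector $z=\operatorname{avg}t+N(0,\rho^2I)$.

*Figure 3: Find, project and square.*

To read the output, follow the tensor $\operatorname{avg}v^{\otimes q}\otimes t$. Steps 1 and 2 multiply it by $J^T$, where $J$ is the isometry $W^{\otimes q}\otimes I$ or $I\otimes W'$. Step 3 only regroups its modes. The estimate $\hat T$ is obtained by applying these isometries to $z$ in reverse order.

**Theorem 5.1** (Moment tensors). *The algorithm in Figure 3 is $(\varepsilon,\delta)$-differentially private. There is an absolute constant $C_0$ such that, if*
$$n\ge C_0\,\frac{\ln(e/\delta)}{\varepsilon}\left(\frac{L^{5/2}\sqrt d}{\alpha^2}+\frac{L^6}{\alpha^4}\right),\tag{1}$$
*then $\mathbb E\|\hat T-\operatorname{avg}x^{\otimes k}\|^2\le\alpha^2$. In this case the algorithm runs in time $\mathrm{poly}(n,d,L)$, and any entry of $\hat T$ can be computed in time $k\cdot\mathrm{poly}(n,d)$.*

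*Proof.* There are $L$ rounds, and so at most $L(L+1)+1\le B$ accesses to the data. Privacy follows from Lemma 3.3.

For an isometry $J$ and any tensors $T,Z$ of matching dimensions,
$$\|T-JZ\|^2=\|T-JJ^TT\|^2+\|J^TT-Z\|^2 .$$
The squared error is therefore the sum of the squared projection errors in Steps 1 and 2, plus the squared norm of the final noise. By Lemma 4.2, the projection errors total at most the sum of $\|(I-P_Y)A\|^2$ over all calls to the range finder.

The $L$ calls in Step 1 of the first round have $D=d$. Each $W$ has at most $Lh$ columns, and each $W'$ has at most $h$. So every other access has dimension at most $L^2h^2$. Applying Lemma 3.2 to each call, conditioned on the past, gives
$$\mathbb E\|\hat T-\operatorname{avg}x^{\otimes k}\|^2\le\frac{2B}r+2\rho^2\big(Ld+BL^2h^2\big).$$
The first term is at most $\alpha^2/2$. Since $h=O(L^2/\alpha^2)$, the second is
$$O\left(\frac{\lambda^2L^4}{\alpha^2n^2}\Big(Ld+\frac{L^8}{\alpha^4}\Big)\right),$$
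which is at most $\alpha^2/2$ by (1).

Condition (1) also gives $h\le n$. Inner products between the vectors $w(x_u)$ are products of powers of short inner products, so Lemma 3.4 gives the running time.

To compute $\langle\hat T,e_{i_1}\otimes\cdots\otimes e_{i_k}\rangle$, pass this product tensor through the same maps $J^T$ and regroupings. It remains a product of short vectors throughout. Finish by taking the inner product with $z$. ∎

### 5.2 Marginals

**Theorem 5.2** (Marginals). *Let $S$ be uniform among the $k$-subsets of $[d]$, or let it have a given product distribution. Suppose (1) holds with $L=\log_2(2d/\alpha)$ and a larger absolute constant. Then an $(\varepsilon,\delta)$-differentially private algorithm computes, in time $\mathrm{poly}(n,d)$, a summary that defines tables $\hat M_S$ with average error $\alpha$.*

*From the summary, any cell $\hat M_S(b)$ can be evaluated to within $\gamma$, with probability $1-\beta$, in time $\mathrm{poly}(n,d,1/\gamma,\log(1/\beta))$.*

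*Proof.* Write $\chi_U(x)=\prod_{i\in U}x(i)$ and $f(U)=\operatorname{avg}\chi_U$. Then
$$M_S(b)=2^{-|S|}\sum_{U\subseteq S}f(U)\chi_U(b).$$
We will construct estimates $\hat f(U)$ and define $\hat M_S$ by the same formula. By Parseval's identity,
$$\sum_b\big(\hat M_S(b)-M_S(b)\big)^2=\mathbb E_{U\subseteq S}\big(\hat f(U)-f(U)\big)^2,\tag{2}$$
where $U$ is a uniformly random subset of $S$.

*Reduction to a product distribution.* If $S$ has a product distribution, so does $U$, with inclusion probabilities $p_i\le1/2$. If $S$ is a uniform $k$-set, Lemma A.1 bounds the law of $U$ by 12 times the product law with $p_i=k/(2d)$.

Let $\pi$ be the product law with probabilities $p_i'=\min\{p_i,(d-1)/(2d)\}$. Passing to $\pi$ costs a further factor of at most $(d/(d-1))^d\le4$. In both cases, the law of $U$ is at most $48\pi$.

*Reduction to a tensor.* Put $\theta_i=-\frac12\ln(1-2p_i')$, so that a Poisson variable of mean $\theta_i$ is odd with probability $p_i'$. Then $\theta=\sum_i\theta_i\le d^2$. Let $\alpha'=\alpha/16$ and $m=\lceil d^4/\alpha'^2\rceil$. Define a distribution $\omega$ on $\{0,\dots,d\}$ by $\omega_i=\theta_i/m$ for $i\ge1$ and $\omega_0=1-\theta/m$.

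Apply Theorem 5.1, with order $m$ and error $\alpha'$, to the unit vectors
$$\big(\sqrt{\omega_0},\ \sqrt{\omega_1}\,x(1),\ \dots,\ \sqrt{\omega_d}\,x(d)\big).$$
Our hypothesis on $n$ allows this, since $\log m=O(\log(2d/\alpha))$.

For a tuple $\mathbf i\in\{0,\dots,d\}^m$, let $U(\mathbf i)$ be the set of nonzero symbols that occur an odd number of times. The true tensor has entry $\sqrt{\omega^m(\mathbf i)}\,f(U(\mathbf i))$ at $\mathbf i$. Let $g(\mathbf i)$ be $\hat T_{\mathbf i}/\sqrt{\omega^m(\mathbf i)}$, clipped to $[-1,1]$. Then
$$\mathbb E\ \mathbb E_{\mathbf i\sim\omega^m}\big(g(\mathbf i)-f(U(\mathbf i))\big)^2\le\alpha'^2 .$$

*The estimate.* Given $U$ in the support of $\pi$, run the following procedure.

1. Draw independent $N_i\sim\mathrm{Poisson}(\theta_i)$, conditioned to be odd exactly when $i\in U$.
2. If $\sum_iN_i>m$, return $0$.
3. Otherwise, arrange $N_i$ copies of each $i$, padded with zeros, in a uniformly random tuple $\mathbf i$. Return $g(\mathbf i)$.

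Let $\hat f(U)$ be the expected value returned. Outside the support of $\pi$, let $\hat f(U)=0$.

When $U\sim\pi$, the $N_i$ are unconditioned independent Poisson variables. Given the number of nonzero symbols, $\mathbf i$ then has the same law as under $\omega^m$. That number is $\mathrm{Poisson}(\theta)$ here and $\mathrm{Bin}(m,\theta/m)$ under $\omega^m$. By Le Cam's inequality, the total variation distance is at most $\theta^2/m\le\alpha'^2$.

Squared errors are at most 4, so Jensen's inequality gives $\mathbb E\,\mathbb E_\pi(\hat f-f)^2\le5\alpha'^2$. By (2), the squared average error is at most $240\alpha'^2\le\alpha^2$.

Finally, $\hat M_S(b)$ is the mean of a variable in $[-1,1]$ that can be sampled in polynomial time. Hoeffding's inequality gives the evaluation bound. ∎

## 6 Hardness of worst-case error

The notation in this section is independent of Sections 3–5. We identify $\{\pm1\}$ with $\mathbb F_2$. A *noisy parity example* for $s\in\mathbb F_2^m$ is a pair $(g,\langle g,s\rangle+e)$, where $g$ is uniform in $\mathbb F_2^m$ and $e\sim\mathrm{Bernoulli}(\eta)$.

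**Assumption 6.1.** For every $c$ there are constants $\kappa$ and $\eta<1/2$ with the following property. For all large $m$, no randomized circuit of size $m^c$ recovers every $s$ of weight $\kappa$ from noisy parity examples with probability $2/3$.

This is a weak form of the usual conjecture on sparse noisy parities [FGKP09]. The best known algorithms take time $m^{\Omega(\kappa)}$; see [Val15].

**Theorem 6.2** (Worst-case error). *Under Assumption 6.1, for every integer $C\ge1$ there is a $k$ such that the following holds for all large $d$ and all $d^{1/C}\le n\le d^C$. No algorithm on $n$ records has all three of these properties:*

1. *It is $(1,1/(4n))$-differentially private.*
2. *It runs in time $d^C$.*
3. *On every database, with probability $2/3$, it outputs a circuit that computes every cell of every $k$-way table to within $\alpha=2^{-(\log_2d)^{2/3}}$.*

### 6.1 A comparison test

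Number the records $u=0,\dots,n-1$, and consider thresholds $t=0,\dots,n$. Write both with $w^2$ binary digits, most significant first, where $w=\lceil\sqrt{\log_2(n+1)}\,\rceil$. Let $y(t)$ consist of a coordinate $y_0=1$ followed by the digits of $t$.

**Lemma 6.3.** *There are explicit maps $G_u$, whose coordinates are polynomials over $\mathbb F_2$ of degree at most three in a string $r$ of $\mathrm{poly}(w)$ bits, such that*
$$\mathbb E_r(-1)^{\langle G_u(r),y(t)\rangle}=4^{-w}\,\mathbf 1[u<t].$$

*Proof.* Index the digit positions by pairs $(a,b)\in[w]^2$. Consider the condition that $u$ and $t$ agree before position $(a,b)$, where $u$ has a 0 and $t$ has a 1. Since $y_0=1$, this is a linear system $\Lambda_{u,a,b}\,y(t)=0$. It holds at exactly one position if $u<t$, and at none otherwise.

For $\xi,\zeta\in\mathbb F_2^w$, let $q_1,q_2,\dots$ list the polynomials $\xi_a\xi_{a'}$ and $\zeta_a\zeta_{a'}$ for $a<a'$, together with $1+\sum_a\xi_a$ and $1+\sum_a\zeta_a$. They all vanish exactly when $\xi$ and $\zeta$ are standard basis vectors. Let $r$ consist of $\xi$, $\zeta$, vectors $h_{a,b}$ and bits $\gamma_l$. Define $G_u$ by
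$$\langle G_u(r),y\rangle=\sum_{a,b}\xi_a\zeta_b\,\langle h_{a,b},\Lambda_{u,a,b}\,y\rangle+y_0\sum_l\gamma_l\,q_l(\xi,\zeta).$$
Averaging the sign over $\gamma$ gives zero unless $(\xi,\zeta)=(e_a,e_b)$ for some position. Each such pair has probability $4^{-w}$. Averaging over $h_{a,b}$ then leaves $\mathbf 1[\Lambda_{u,a,b}\,y(t)=0]$. ∎

### 6.2 Running the test with constantly many bits

Set $\sigma=62C$, $N=4\sigma$ and $J=13C$. A *slot* is a triple $v=(A,b,c)$, where $A$ is a 3-subset of $[N]$, $b\in[N]$ and $c\in[J]$. Let $K$ be the number of slots. It depends only on $C$, and $K\ge4\sigma$.

Let $M=2^\mu$, where $\mu$ is the largest multiple of $K$ with $KM^5\le d/2$. For large $d$ we have $n\le M^{6C}$ and $1+w^2\le J\mu$. Pad $y(t)$ and $G_u$ with zeros, and split each into $J$ blocks of $\mu$ bits. A subscript $c$ denotes block $c$.

Since $G_u$ is cubic, expanding and grouping monomials gives maps $G_{u,A}$ with
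$$G_u(r_1+\dots+r_N)=\sum_{|A|=3}G_{u,A}\big((r_a)_{a\in A}\big).$$

**Probes.** To draw a *probe* $Q$ for threshold $t$, choose independently:

- uniform indices $j_1,\dots,j_N\in[M]$;
- shares $y^1,\dots,y^N\in\mathbb F_2^{J\mu}$, uniform subject to having sum $y(t)$;
- a uniform label $\ell_e\in[M^{1/K}]$ for each unordered pair $e$ of slots.

For each slot $v=(A,b,c)$, the probe contains the *address*
$$Q_v=\big(v,\ (j_a)_{a\in A},\ y^b_c,\ (\ell_e)_{e\ni v}\big).$$
There are at most $KM^5\le d/2$ possible addresses.

**Arrays.** For each $u$, draw independent uniform strings $r_u(a,j)$ and bits $\tau_u(e,\ell)$. The array $z_u$ holds one bit at each address:
$$z_u(Q_v)=\Big\langle G_{u,A}\big((r_u(a,j_a))_{a\in A}\big)_c\,,\ y^b_c\Big\rangle+\sum_{e\ni v}\tau_u(e,\ell_e).$$
Call the first term the *payload* and the second the *mask*. The masks cancel in the sum over all slots, so
$$\sum_vz_u(Q_v)=\Big\langle G_u\Big(\sum_ar_u(a,j_a)\Big),\ y(t)\Big\rangle.\tag{3}$$

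The next lemma says that, without record $i$, two probes cannot tell thresholds $i$ and $i+1$ apart.

**Lemma 6.4.** *Let $Q,Q'$ be independent probes for $t,t'\in\{i,i+1\}$. Define their* view *to be the set $\{v:Q_v=Q'_v\}$, together with the bits $z_u(Q_v)$ and $z_u(Q'_v)$ for all $v$ and all $u\ne i$. For large $d$, the views for the four choices of $(t,t')$ are within $n^{-5}$ of each other in total variation.*

*Proof.* Let $\Gamma$ be the graph on slots whose edges are the pairs $e$ with $\ell_e\ne\ell'_e$. Call the indices and labels *good* if both of the following hold:

- $j_a=j'_a$ for fewer than $\sigma$ values of $a$;
- every set of between $\sigma$ and $K/2$ slots has an edge of $\Gamma$ leaving it.

A set of that size has at least $\sigma K/2$ pairs leaving it. So the probability of not being good is at most $2^NM^{-\sigma}+2^KM^{-\sigma/2}\le n^{-5}$. The law of the indices and labels does not depend on $(t,t')$. We fix a good choice and show that the four views are then identically distributed.

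First, $\Gamma$ has a component with more than $K/2$ slots. Otherwise every component would have fewer than $\sigma$ slots, and some union of components would have size in $[\sigma,2\sigma]$, contradicting goodness. Call the slots outside this component *exposed*. By goodness, there are fewer than $\sigma$ of them. A slot with $Q_v=Q'_v$ is isolated in $\Gamma$, and so it is exposed.

Next, fix $u$ and consider its masks. Those of $Q$ are uniform among vectors with sum zero. The difference between the masks of $Q$ and $Q'$ is independent of them, and is uniform among vectors with sum zero on each component of $\Gamma$. Hence, given all payloads, the law of the $2K$ bits seen from $z_u$ depends only on the two totals (3) and on the payloads of the exposed slots.

Now condition on the shares, and on the strings $r_u(a,j_a)$ and $r_u(a,j_a')$, that the exposed slots use. These determine the exposed payloads and the set $\{v:Q_v=Q'_v\}$. They include fewer than $N$ shares of each probe, so their law does not depend on $(t,t')$.

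They also involve fewer than $3\sigma$ values of $a$. So some other $a$ has $j_a\ne j'_a$. The sums $\sum_ar_u(a,j_a)$ and $\sum_ar_u(a,j'_a)$ therefore remain uniform and independent, also across different $u$. By Lemma 6.3, the totals are independent bits with biases $4^{-w}\mathbf 1[u<t]$ and $4^{-w}\mathbf 1[u<t']$. For $u\neq i$, these biases do not depend on $(t,t')$. ∎

### 6.3 Tracing a record

*Proof of Theorem 6.2.* Let $m=\lfloor d/2\rfloor$. By Lemma B.1, choose $\kappa$ and $\eta$ so that circuits of size $m^{10C}$ cannot distinguish noisy parity examples from uniform ones with advantage $m^{-10C}$. Put $k=K(\kappa+1)$. Suppose that an algorithm $\mathcal M$ has all three properties.

*The database.* Give each address $\omega$ an independent uniform key $s_\omega\in\mathbb F_2^m$ of weight $\kappa$. Assign the addresses to distinct, uniformly random positions in $\{m+1,\dots,d\}$.

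Record $x_u$ has a uniform vector $g_u$ in its first $m$ positions. At the position of $\omega$ it holds
$$z_u(\omega)+\langle g_u,s_\omega\rangle+e_{u,\omega},$$
where the $e_{u,\omega}\sim\mathrm{Bernoulli}(\eta)$ are independent. Its remaining bits are uniform.

For a probe $Q$, let $S(Q)$ consist of the positions of its $K$ addresses and the support of $\sum_vs_{Q_v}$. Then $|S(Q)|\le k$, and the parity of $x_u$ on $S(Q)$ is the total (3) plus $K$ noise bits. For any fixed keys, positions and probe for $t$, we get
$$\mathbb E\,\chi_{S(Q)}(x_u)=\beta\,\mathbf 1[u<t],\qquad\beta=(1-2\eta)^K4^{-w}.$$
Here $\beta=2^{-O(\sqrt{\log d})}$, so $2^k\alpha\le\beta/8$ for large $d$.

*Some record is traced.* From the output of $\mathcal M$, estimate $\operatorname{avg}\chi_S$ by summing, with signs, the cells of a fixed $k$-way table containing $S$. Clip the sum to $[-1,1]$ and call it $F(S)$. Let $p_t=\mathbb E_QF(S(Q))$, where $Q$ is a fresh probe for $t$. Thus $p_t$ is a function of the keys, the positions and the output.

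Given the keys and positions, the records are independent. If $F$ were exact, Chebyshev's inequality would give $p_n-p_0\ge\beta/2$, except with probability $O(1/(n\beta^2))=o(1)$. When $\mathcal M$ is accurate, $F$ has error at most $\beta/8$. So $p_n-p_0\ge\beta/4$ with probability at least $1/2$. It follows that some fixed $i$ satisfies
$$\Pr\big[p_{i+1}-p_i\ge\beta/(4n)\big]\ge1/(2n).$$

Now run $\mathcal M$ on the database $X^{-i}$, in which $x_i$ is replaced by a fixed record. Apply the privacy guarantee for each fixed choice of keys, positions and records. The event above still has probability at least $1/(4en)$. In this experiment, therefore,
$$\mathbb E(p_{i+1}-p_i)^2\ge\frac{\beta^2}{64e\,n^3}\ge n^{-4}.\tag{4}$$

*An absent record is not traced.* In the same experiment,
$$\mathbb E(p_{i+1}-p_i)^2=\sum_{t,t'\in\{i,i+1\}}(-1)^{t+t'}\,\mathbb E\big[F(S(Q))\,F(S(Q'))\big],\tag{5}$$
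where $Q,Q'$ are independent probes for $t,t'$. Each term on the right applies the same efficient test to $(X^{-i},S(Q),S(Q'))$.

Fix $Q$ and $Q'$. Take the addresses $\omega$ that lie in neither probe, one at a time, and replace the corresponding bit of every record $u\ne i$ by a uniform bit. The key $s_\omega$ is used nowhere else. So, given $n-1$ examples that are either noisy parities for $s_\omega$ or uniform, we can simulate the experiment before or after the replacement.

For large $d$, this simulation and the test fit in a circuit of size $m^{10C}$, because $k$ affects only constant factors. All the replacements together change each term of (5) by at most $2d\,m^{-10C}\le n^{-5}$.

After the replacements, $(X^{-i},S(Q),S(Q'))$ can be sampled from the view of Lemma 6.4 alone. The view tells us which of the $2K$ addresses coincide, and gives their array bits. We draw keys, positions and noise for those addresses, draw the $g_u$, and fill all other positions uniformly.

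The four expectations in (5) therefore agree to within $O(n^{-5})$, and their signed sum is $O(n^{-5})$. This contradicts (4). ∎

## A Comparing two binomial distributions

**Lemma A.1.** *Let $1\le k\le d$, and let $U$ be a uniform subset of a uniform $k$-subset of $[d]$. The law of $U$ is at most 12 times the product law with inclusion probability $p=k/(2d)$.*

*Proof.* The two laws are equal for $k=d$, so let $k<d$. Both are uniform given the size of the set. It is therefore enough to compare the mass functions $a(j)$ of $\mathrm{Bin}(k,1/2)$ and $b(j)$ of $\mathrm{Bin}(d,p)$.

From $j$ to $j+1$, the ratio $a/b$ is multiplied by $\frac{(k-j)(2d-k)}{(d-j)k}$. This factor exceeds one exactly when $j<k/2$. So the ratio is largest at $j^*=\lceil k/2\rceil$, where $a(j^*)\le1/\sqrt k$.

By Chebyshev's inequality, $b$ puts mass at least $1/2$ on at most $3\sqrt k$ integers. Its mode $\lfloor k/2\rfloor$ thus has mass at least $1/(6\sqrt k)$. For odd $k$,
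$$\frac{b(j^*)}{b(j^*-1)}=\frac{(2d-k+1)k}{(2d-k)(k+1)}\ge\frac12 .$$
In either case, $b(j^*)\ge1/(12\sqrt k)$. ∎

## B From search to decision

The following reduction is standard.

**Lemma B.1.** *Under Assumption 6.1, for every $c\ge1$ there are $\kappa$ and $\eta<1/2$ such that the following holds for all large $m$. No circuit of size $m^c$ has advantage $m^{-c}$ in distinguishing uniform examples from noisy parity examples for a uniform $s$ of weight $\kappa$.*

*Proof.* Take $\kappa$ and $\eta$ from the assumption with exponent $3c+4$, and suppose a distinguisher exists. To decide whether $s_j=1$, resample coordinate $j$ of every example. If $s_j=0$, the law of the examples is unchanged. If $s_j=1$, they become uniform.

Permuting the coordinates at random makes the secret uniform of weight $\kappa$. So $m^{2c+1}$ independent runs of the distinguisher determine $s_j$, except with probability $e^{-\Omega(m)}$. Doing this for every $j$ recovers $s$ with a circuit of size at most $m^{3c+4}$, a contradiction. ∎
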